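\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\newtheorem*{rigidthm}{Rigidity Theorem}
\newtheorem*{shapethm}{Shape Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}

\begin{document}

\title[Rigidity of unicritical polynomials with large denominators]
{Combinatorial rigidity for unicritical polynomials\\ with large rotation denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an infinitely renormalizable polynomial $z\mapsto z^d+c$ is combinatorially rigid, and that the Multibrot set is locally connected at $c$, whenever $\limsup q_m/n_m>0$. Here $n_m$ is the period of the $m$-th renormalization and $q_m$ is the denominator of the rotation number at its dividing fixed point. The main step is to show that the nonzero critical values of the multiplier maps stay a definite distance away from the unit disk, for all periods. It also follows that every hyperbolic component contains a round disk comparable to its diameter.
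\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 2$, let
$$
f_c(z)=z^d+c,\quad c\in\C,
$$
and let $\MM=\MM_d$ be the {\it Multibrot set}, formed by the parameters with connected Julia set. A map $f_c$, $c\in \MM$, with only repelling cycles is {\it combinatorially rigid} if no other parameter has the same combinatorics. All such maps are expected to be rigid. For $d=2$ this is the conjecture that the Mandelbrot set is locally connected (MLC).

Yoccoz \cite{H} for $d=2$, and Avila, Kahn, Lyubich and Shen \cite{AKLS} for all $d$, proved rigidity of the maps that are at most finitely renormalizable. Each of the remaining parameters lies in an infinite nest
$$
\MM=\MM^0\supset\MM^1\supset\MM^2\supset\dots
$$
of little Multibrot copies, of periods $1=n_0<n_1<\dots$, and rigidity means that the nest shrinks to a point. Let $p_m/q_m\in(-1/2,1/2]$ be the combinatorial rotation number at the dividing fixed point of the renormalization of period $n_m$.

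There are two kinds of results on such nests. Those of the first kind derive rigidity from geometric control of the renormalizations. They cover high type \cite{Ly}, bounded type \cite{K,DL2}, several unbounded primitive types \cite{KL1,KL2,KKL}, and certain satellite types \cite{CS,DL1}; see \cite{Ch} for higher degree and \cite{D} for a survey. They restrict the combinatorics on every deep level.

Results of the second kind, due to Levin \cite{L1,L2}, need a large rotation denominator on a subsequence of levels only. For $d=2$, Levin proved rigidity if $\limsup n_m^{-1}\log|p_m|>0$ and, for satellite renormalizations, if $\limsup n_m^{-1}\log q_m>0$. We replace this exponential growth by linear growth, in every degree and for every type of renormalization.

\begin{rigidthm}
Let $f_c$, $c\in\MM_d$, have only repelling cycles. Assume that either $f_c$ is at most finitely renormalizable, or
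\begin{equation}\label{cond}
\limsup_{m\to\infty}\frac{q_m}{n_m}>0 .
\end{equation}
Then $f_c$ is combinatorially rigid and $\MM_d$ is locally connected at $c$.
\end{rigidthm}

The first alternative is the theorem of \cite{AKLS}, which we quote. Our contribution is the second. It puts no condition on the numerators, nor on the levels outside a subsequence. Besides the two criteria above, it contains the satellite criterion of \cite{L2}, whose hypotheses include $\limsup q_m/n_m^2>0$. It also contains the class for which Cheraghi and Shishikura \cite{CS} proved rigidity by near-parabolic renormalization: there $n_{m+1}=n_mq_m$ and $q_{m+1}\geq q_m^2$, so $q_m/n_m$ is nondecreasing. It says nothing about bounded combinatorics.

We deduce the theorem from a uniform estimate in the parameter plane. For a hyperbolic component $W$, let $\psi_W:\D\to W$ be a Riemann map sending $0$ to the center. Limbs are recalled in \S\ref{facts}.

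\begin{shapethm}
There are $R>1$ and $C>0$, depending only on $d$, such that the following holds for every hyperbolic component $W$ of $\MM_d$, of any period $n$.
\begin{enumerate}
\item The map $\psi_W$ extends holomorphically to $\D_R$, where $|\psi_W-\psi_W(0)|\leq C|\psi_W'(0)|$.
\item $W$ contains a round disk of radius $C^{-1}\diam W$. In particular, $\sum_W(\diam W)^2<\infty$.
\item If $L$ is a limb of $W$ with denominator $q\geq Cn$, then
$\displaystyle\diam L\leq C\,\frac nq\,\diam W$.
\end{enumerate}
\end{shapethm}

Thus all limbs have diameter $O(n/q)$. The earlier bounds valid for all periods, with $d=2$, were $O(4^n/|p|)$ and, for satellite $W$, $O(8^n/q)$; see \cite{L1,L2}. Parts (1) and (2) go in the direction of Conjecture 1.2 of \cite{D} on the geometry of hyperbolic components. They rest on Theorem \ref{critical} below, which answers a question of Belova and Gorbovickis \cite{BG} on the critical values of the multiplier maps.

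The overall scheme is Levin's: continue $\psi_W$ across the unit circle, confine the limb by the Yoccoz inequality, and remove constants by straightening. From \cite{L1} we also take the identity which attaches an invariant quadratic differential to a critical point of the multiplier. The mass balance for such a differential is the form of Thurston's contraction principle used by Epstein \cite{E} and Levin. What is new is a lower bound for the loss of mass that does not depend on the period. The reason for it is that $f_c^n$, although of degree $d^n$, has at most $n$ critical values, while the differential has $O(n)$ zeros and poles. So the complexity per point of the cycle is bounded. No {\it a priori} bounds for renormalizations are used.

The paper is organized as follows. In \S\ref{sec2} we state the main estimate and prove it for multipliers away from $1$. Multipliers close to $1$ need a different argument, given in \S\ref{sec3}. In \S\ref{sec4} we pass to the parameter plane and derive both theorems.

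\medskip
{\bf Basic notation and terminology.}\\
$D(a,r)=\{|z-a|<r\}$, $\D_r=D(0,r)$, $\D=\D_1$;\\
Periods are exact periods, and critical points and values are the finite ones;\\
A quadratic differential $Q(z)\,dz^2$ is identified with the function $Q$;\\
$g^*Q=(Q\circ g)\,(g')^2$ and $F_*Q=\sum g^*Q$, the sum being over the local branches $g$ of $F^{-1}$;\\
Integrals with no indicated measure are taken with respect to area.

\section{Invariant quadratic differentials}\label{sec2}

In this section and the next, $f=f_c$, and $B$ is a cycle of $f$ of period $n$ and multiplier $\rho\neq0,1$. We put $F=f^n$ and $\ell=\log|\rho|$. The set $P$ of critical values of $F$ has at most $n$ points. No constant in these two sections depends on $c$, $n$ or $d$.

A rational function $Q$ is {\it adapted} to $B$ if
\begin{enumerate}
\item $f_*Q=Q$ and $Q(z)\to0$ as $z\to\infty$;
\item $Q(z)=(z-b)^{-2}+O(|z-b|^{-1})$ at every $b\in B$;
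\item $Q$ has at most $n$ other poles in $\C$, and they are simple and are critical points of $F$.
\end{enumerate}

The main technical result of the paper is the following.

\begin{thm}\label{gap}
There is an absolute constant $\delta>0$ such that $|\rho|\geq1+\delta$ whenever some $Q$ is adapted to $B$.
\end{thm}

Let $Q$ be adapted to $B$. Since $F_*Q=Q$, the {\it loss}
$$
\Lambda=\sum_g|g^*Q|-|Q|,
$$
with $g$ running over the branches of $F^{-1}$, is nonnegative. By the triangle inequality, for any branch $g$ and any other branch $\tilde g$,
\begin{equation}\label{two}
\Lambda\geq|g^*Q|+|Q-g^*Q|-|Q|,\qquad \Lambda\geq|g^*Q|+|\tilde g^*Q|-|Q|.
\end{equation}

\begin{lemma}[compare \cite{E,L1}]\label{mass}
The differential $Q\,dz^2$ has at most a simple pole at $\infty$ and at most $3n$ zeros on the sphere, counted with multiplicity. Moreover,
$$\int_\C\Lambda=2\pi n\ell .$$
In particular, $\ell\geq0$.
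\end{lemma}

\begin{proof}
If $Q=a_1z^{-1}+a_2z^{-2}+O(z^{-3})$ at $\infty$, then summation over the $d$ roots of $y^d=z-c$ gives $f_*Q=d^{-1}a_2z^{-2}+O(z^{-3})$. So $a_1=a_2=0$, which is the first claim. A quadratic differential on the sphere has four more poles than zeros, and the second claim follows.

Let $V_r=\bigcup_{b\in B}D(b,r)$. Then $|Q|$ is integrable outside $V_r$, and a change of variables gives
$$
\int_{\C\sm V_r}\Lambda=\int_{\C\sm F^{-1}(V_r)}|Q|-\int_{\C\sm V_r}|Q| .
$$
As $r\to0$, the component of $F^{-1}(V_r)$ containing $b\in B$ is asymptotically the disk $D(b,r/|\rho|)$. The other components shrink to points near which $|Q|$ is integrable. Hence the right-hand side tends to $2\pi n\ell$.
\end{proof}

We will use two elementary tools. First, assume that $|\rho|\leq2$ and that the branch of $F^{-1}$ fixing $b\in B$ is holomorphic, hence univalent, on $D(b,s)$. By the Koebe theorem, $F$ maps $D(b,s/8)$ univalently into $D(b,s)$. The Cauchy estimates then give
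\begin{equation}\label{taylor}
|F(z)-b-\rho(z-b)|\leq128\,|z-b|^2/s\quad\text{for } |z-b|\leq s/16 .
\end{equation}

The second tool is a standard way of attaching one scale to each point of a finite set. We use it in the spirit of the counting lemma of Benjamini and Schramm \cite{BS}.

\begin{lemma}\label{net}
For every finite nonempty $Z\subset\C$ there is a function $t:Z\to(0,\infty]$ such that
\begin{enumerate}
\item $|e-e'|\geq\min\{t(e),t(e')\}$ for distinct $e,e'\in Z$;
\item for every $a\in Z$ and $r>0$ there is $e\in Z$ with $t(e)\geq r$ and $|a-e|<r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order $Z$ so that each point is one of the farthest from the set of its predecessors. Let $t$ be the distance to that set, with $t=\infty$ for the first point. This gives (1). Since $t$ is nonincreasing, the points with $t\geq r$ form an initial segment, and the choice of the next point gives (2).
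\end{proof}

\begin{prop}\label{away}
For every $\eta\in(0,1)$ there is $\ell_0>0$ with the following property. If $Q$ is adapted to $B$ and $|\rho-1|\geq\eta$, then $\ell\geq\ell_0$.
\end{prop}

\begin{proof}
We may assume that $|\rho|\leq2$. In this proof $C$ stands for constants depending only on $\eta$.

For $b\in B$, let $s_b<\infty$ be the largest radius such that the branch $g_b$ of $F^{-1}$ fixing $b$ is holomorphic on $D(b,s_b)$. We will show that if $\ell$ is small, then some $g_b$ extends further.

Let $\kappa=\eta/1000$. By (\ref{taylor}), $b$ is the only fixed point of $F$ in $D(b,4\kappa s_b)$. This disk contains no critical points of $F$ either. Therefore the disks $D_b=D(b,2\kappa s_b)$ are pairwise disjoint, and $b$ is the only pole of $Q$ in $D_b$. Comparing areas, we get for all $z\in\C$ and $r>0$
\begin{equation}\label{pack}
\#\{b\in B:\ r\leq s_b\leq2r,\ |z-b|\leq5s_b\}\leq C .
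\end{equation}

\smallskip
{\it Step 1: choice of $b$.}
Let $Z\subset \C$ consist of $P$, the zeros and poles of $Q$, and the zeros of $(Q')^2-Q^3$. The last function is asymptotic to $3(z-b)^{-6}$ at $b\in B$, so it is nonzero, and its degree is at most $10n$. Thus $\#Z\leq16n$, even when the zeros of $Q$ are counted with multiplicity. Let $t$ be given by Lemma \ref{net}. For a small $\eps>0$, put
$$
N_b=\#\{e\in Z\cap D(b,5s_b):\ t(e)\geq\eps s_b\},\qquad
Y_b=\{z\in D(b,4s_b):\ \dist(z,Z)>\eps s_b\}.
$$
At most one of the points counted by $N_b$ has $t(e)\geq10s_b$. For the others, $t(e)/10<s_b\leq t(e)/\eps$. So (\ref{pack}) gives $\sum_b N_b\leq Cn\log(1/\eps)$. If $z\in Y_b$, then $\eps s_b<\dist(z,Z)<4s_b$, because $b\in Z$. So by (\ref{pack}) again, each point lies in at most $C\log(1/\eps)$ of the sets $Y_b$.

Using Lemma \ref{mass} and the disjointness of the $D_b$, and averaging over $B$, we find $b$ such that
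\begin{equation}\label{typical}
N_b\leq C\log\frac1\eps,\qquad \#(Z\cap D_b)\leq C,\qquad \int_{Y_b\cup D_b}\Lambda\leq C\ell\log\frac1\eps ,
\end{equation}
where the second count includes the multiplicities of the zeros of $Q$.

Make an affine change of coordinate so that $b=0$ and $s_b=1$, transforming $Q$ as a quadratic differential. This preserves the function $(Q')^2/Q^3$ and the measure $\Lambda\,dx\,dy$. Now $Z\cap\D_{9/2}$ is covered by $N_b$ disks of radius $\eps$. Since $\eps\log(1/\eps)\to0$, we can fix $\eps=\eps(\eta)$ so small that the concentric disks of radius $3\eps$ miss some circle $|z|=r_1$ with $2\leq r_1\leq 3$, and some radial segment joining $|z|=\kappa$ to that circle. Let $\Gamma$ be the union of the circle and the segment. The $\eps$-neighborhood of $\Gamma$ lies in $Y_b$.

Suppose that the proposition fails, and take a sequence of examples, so normalized, with $\ell\to0$. We omit the index and pass to subsequences freely. We may assume that the sets $\Gamma$ converge, and we replace $\Gamma$ and $r_1$ by their limits. We may also assume that $Z\cap\D_{2\kappa}$ converges to a finite set $Z_\infty$. Let $V$ be the union of $\D_{2\kappa}\sm Z_\infty$ with the $\eps/2$-neighborhood of $\Gamma$. Then $V$ is a domain, each compact subset of $V$ eventually misses $Z$, and $\int_V\Lambda\to0$.

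Fix $r_0<\kappa/2$ such that $\overline\D_{4r_0}\cap Z_\infty=\{0\}$.

\smallskip
{\it Step 2: $|Q|$ is bounded below on compact subsets of $V$.}
On a disk $D\Subset V$, the function $y=2Q^{-1/2}$ is holomorphic and nowhere zero, and $(y')^2=(Q')^2/Q^3\neq1$. By Miranda's theorem \cite{Mir}, the holomorphic functions on a domain satisfying $y\neq0$ and $y'\neq1$ everywhere form a normal family. As $V$ is connected, along a subsequence $|y|$ is either locally bounded on $V$ or tends to $\infty$ locally uniformly. But $z^2Q(z)$ is holomorphic on $\D_{2\kappa}$ and equals $1$ at the origin, so $|Q|\geq r_0^{-2}$ somewhere on $|z|=r_0$. Hence $|y|$ is locally bounded.

\smallskip
{\it Step 3: the weights of the branches.}
Let $D\Subset V$ be a disk, and choose in each example a branch $g$ of $F^{-1}$ on $D$. Since $F$ maps the poles of $Q$ into $Z$, the {\it weight} $\chi_g=g^*Q/Q$ is holomorphic on $D$. By (\ref{two}) and Step 2,
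$$
\int_D\big(|\chi_g|+|1-\chi_g|-1\big)\to0 .
$$
So the weights are bounded in $L^1(D)$, hence normal, and their limits take values in $[0,1]$. Thus every limit is a constant in $[0,1]$.

Let us show that for $g=g_b$, near the circle $|z|=r_0$, this constant is $1$. The zeros $z_j$ of $Q$ in $\D_{4r_0}$ are bounded in number and tend to $0$. By the Koebe theorem, $\D_{r_0/8}\subset g(\overline\D_{r_0})\subset\D_{2r_0}$. So $\chi_g$ is meromorphic on $\overline\D_{r_0}$, with poles $z_j$ and zeros $F(z_j)$, up to cancellation, and $\chi_g(0)=1$. By Jensen's formula, the mean of $\log|\chi_g|$ over $|z|=r_0$ equals $\sum_j\log|z_j/F(z_j)|$. This tends to $0$ by (\ref{taylor}), since $|\rho|\to1$.

\smallskip
{\it Step 4: extension of $g_b$.}
Continue $g_b$ along a fixed path in $V\cap\overline\D_{r_1}$ from the circle $|z|=r_0$ to a point of the circle $|z|=r_1$. Call the resulting branch $g$. Continue it once around the latter circle, and call the result $\tilde g$. Step 3, applied along a finite chain of disks, shows that $\chi_g\to1$ and $\chi_{\tilde g}\to1$ on a small disk. If $g\neq\tilde g$, then the second inequality in (\ref{two}) and Step 2 bound $\Lambda$ from below on this disk, which is impossible. So eventually $g=\tilde g$.

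Thus $F$ maps some Jordan curve homeomorphically onto $|z|=r_1$, with inverse $g$. By the argument principle, the polynomial $F$ maps the inside of this curve conformally onto $\D_{r_1}$. Going back along the path, we see that the inverse map extends $g_b$. This contradicts $s_b=1<r_1$.
\end{proof}

\section{Multipliers close to one}\label{sec3}

Theorem \ref{gap} follows from Proposition \ref{away} and the next statement.

\begin{prop}\label{near}
There is an absolute constant $\eta>0$ such that $|\rho-1|\geq\eta$ whenever some $Q$ is adapted to $B$.
\end{prop}

When $\rho$ is close to $1$, many points of $B$ may cluster together, as they do near a satellite bifurcation, and the argument of \S\ref{sec2} does not apply. Instead we compare $Q$ with an explicit differential which is almost invariant wherever $F$ is close to the identity. Let
$$
v(z)=F(z)-z,\qquad\omega=F'/v^2 .
$$
In this section $C$ stands for absolute constants. The basic step is to find a region where $F$ is close to the identity and whose boundary has length $O(n)$ in the metric $|dz/v|$.

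\begin{lemma}\label{region}
If $|\rho-1|<1/2000$, then there is a finite union $\Om\supset B$ of open round disks such that
\begin{enumerate}
\item $F$ is injective on $\Om$, and $|F'-1|\leq1/100$ on $\overline\Om$;
\item $\int_{\partial\Om}|\omega|^{1/2}|dz|\leq Cn$ and $\int_{F(\Om)\sm\Om}|\omega|\leq Cn$;
\item $\int_\Om|F^*\omega-\omega|\leq Cn$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta(z)=\dist(z,P)$ and $\eps=10^{-7}$. The {\it collar} of a disk $D(a,r)$ is the annulus $r\leq|z-a|\leq2r$. Call the disk {\it admissible} if
$$
|v|\leq r/100\ \text{ on } D(a,10r),\qquad\text{and}\qquad r/2\leq\Delta\leq2r/\eps\ \text{ on the collar}.
$$
In this case $|v'|\leq1/100$ on $D(a,9r)$. Each $b\in B$ is the center of an admissible disk. Indeed, if $b\notin P$ we take $r=\eps\Delta(b)$ and use (\ref{taylor}), and if $b\in P$ any small $r$ will do.

For a small absolute constant $\gamma>0$, to be fixed below, consider the bounded set
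$$
G=\{z\notin P:\ |v|\leq\gamma\Delta(z)\ \text{ on } D(z,\eps\Delta(z)/2)\}.
$$

\smallskip
{\it Step 1: $G$ is covered by $Cn$ admissible disks.}
Let polynomials $F_k$ have no critical values in a domain $V$ and converge to the identity on some disk in $V$. Then they converge to the identity locally uniformly on $V$. Indeed, suppose that they do so near one point of a disk $D\subset V$. Their local inverses extend univalently to $D$, form a normal family by the Koebe theorem, and so converge to the identity on $D$. Then so do the $F_k$, and the claim follows by connectedness.

For $z\in G$, let $a\in P$ be a nearest point and write $\Delta=\Delta(z)$. Call $z$ {\it thin} if the annulus $\Delta/100<|w-a|<100\Delta$ misses $P$. By rescaling and the previous paragraph, we can fix $\gamma$ so that the following holds.
\begin{itemize}
\item For every $z\in G$ we have $|v|\leq\Delta/2000$ on $D(z,\Delta/2)$. Hence $D(z,\Delta/20)$ is admissible.
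\item For every thin $z\in G$ we have $|v|\leq\Delta/50$ on the circle $|w-a|=20\Delta$. By the maximum principle, $D(a,2\Delta)$ is admissible.
\end{itemize}
Among the thin points with a given $a$, choose one for which $\Delta$ exceeds half of its supremum. The corresponding disk $D(a,2\Delta)$ contains all of them. So $n$ admissible disks cover the thin points.

Now let $z\in G$ not be thin, so that $\Delta/100<|a'-a|<100\Delta$ for some $a'\in P$. Apply Lemma \ref{net} to $P$ with $r=\Delta/200$. We obtain distinct points $e,e'\in P$, within $r$ of $a$ and $a'$ respectively, with $t(e),t(e')\geq r$. One of them, which we call $e$, satisfies
$$
\Delta/200\leq t(e)\leq101\Delta,\qquad|z-e|\leq102\Delta .
$$
The points $z$ assigned in this way to a given $e$ lie in $D(e,Ct(e))$. Take a maximal $t(e)/3000$-separated set of these points. It has at most $C$ elements, and their disks $D(z,\Delta(z)/20)$ cover all the points assigned to $e$. This completes Step 1.

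\smallskip
{\it Step 2: construction of $\Om$.}
Let $D(a_j,r_j)$, $j\leq Cn$, be admissible disks covering $G\cup B$. If the $j$-th collar lies in $G$, put $r_j'=r_j$. Otherwise call $j$ {\it exposed}. For exposed $j$, the definition of $G$ gives $\sup|v|\geq\gamma r_j/2$ over $D(a_j,3r_j)$. So the function $v(a_j+r_jw)/r_j$ belongs to a fixed compact family of nonzero holomorphic functions on $\D_{10}$. Hence there is $r_j'\in[r_j,2r_j]$ such that
\begin{equation}\label{circle}
|v|\geq r_j/C\quad\text{on the circle } |z-a_j|=r_j' .
\end{equation}
Let $\Om=\bigcup D(a_j,r_j')$. Since $G\subset\Om$, only exposed circles meet $\partial\Om$.

\smallskip
{\it Step 3: the estimates.}
Let $F(z)=F(w)$ with $z\in D(a_j,r_j')$, $w\in D(a_k,r_k')$ and $r_k\leq r_j$. Then $|z-w|\leq r_j/50$, so both points lie in $D(a_j,9r_j)$. Since $|F'-1|\leq1/100$ on this disk, $z=w$. This proves (1).

The first bound in (2) follows from (\ref{circle}). Let $w\in F(\Om)\sm\Om$. The equation $z+\tau v(z)=w$ has a solution in $\Om$ for $\tau=1$ and none for $\tau=0$. By the argument principle, it has a solution $z\in\partial\Om$ for some $\tau\in[0,1]$. This $z$ lies on an exposed circle, say the $j$-th. Then $w\in D(a_j,3r_j)$ and $|v(w)|\geq|v(z)|-|w-z|/100\geq r_j/(2C)$. So each $j$ contributes a bounded amount to the second integral in (2).

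Finally, $F^*\omega(z)=K(z,F(z))\,\omega(z)$, where
$$
K(z,w)=\frac{F'(z)F'(w)(z-w)^2}{(F(z)-F(w))^2}.
$$
On the bidisk $D(a_j,9r_j)^2$ the function $K$ is holomorphic, symmetric, bounded by $2$, and equal to $1$ on the diagonal. So $K-1$ vanishes on the diagonal to second order, and $|K-1|\leq C|z-w|^2/r_j^2$ on $D(a_j,3r_j)^2$. Hence $|F^*\omega-\omega|\leq C/r_j^2$ on $D(a_j,r_j')$, which gives (3).
\end{proof}

From now on $Q$ is adapted to $B$, $|\rho-1|<1/2000$, and $\la=\log\rho\neq0$ is the principal value. Put
$$
\omega_0=\frac{(\rho-1)^2}{\rho}\,\omega,\qquad
X=\{z\in\Om:\ |Q|\leq20|\omega_0|,\ |F^*Q|\leq20|\omega_0|\}.
$$
Like $Q$, the differential $\omega_0$ is asymptotic to $(z-b)^{-2}$ at each $b\in B$.

\begin{lemma}\label{almost}
$\int_X|F^*Q-Q|\leq Cn|\la|^2$.
\end{lemma}

\begin{proof}
Let $H=F^*Q-Q$. For $s\in\R$ put
$$
\Theta_s=|H|+|Q-s\omega_0|-|F^*Q-s\omega_0|\geq0 .
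$$
Apply the first inequality in (\ref{two}) to $g=(F|\Om)^{-1}$ and pull it back to $\Om$. By Lemma \ref{mass}, we get $\int_\Om\Theta_0\leq2\pi n\ell$.

Let $\beta(x,y)=|x|+|y|-|x-y|$. This function is $2$-Lipschitz in $y$, and $0\leq\beta\leq2\min\{|x|,|y|\}$. Put $h=\beta(Q,s\omega_0)$. Then
\begin{equation}\label{diff}
\Theta_s-\Theta_0=\beta(F^*Q,s\omega_0)-h\leq(h\circ F)|F'|^2-h+2|s|\,|F^*\omega_0-\omega_0| .
\end{equation}
Let $V_r=\bigcup_{b\in B}D(b,r)$ with $r$ small. As $h\leq2|Q|$, the function $h$ is integrable away from $B$, even at the other fixed points of $F$. Since $F|\Om$ is injective,
$$
\int_{\Om\sm V_r}\big((h\circ F)|F'|^2-h\big)\leq\int_{F(\Om)\sm\Om}h+\Big(\int_{\Om\sm F(V_r)}h-\int_{\Om\sm V_r}h\Big).
$$
As $h\leq2|s\omega_0|$, the first term on the right is at most $C|s|n|\la|^2$ by Lemma \ref{region}. Near $b\in B$ we have $h=(\beta(1,s)+o(1))|z-b|^{-2}$, so the term in brackets tends to $-2\pi n\ell\,\beta(1,s)$ as $r\to0$. Integrating (\ref{diff}) and using Lemma \ref{region}(3), we obtain
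$$
0\leq\int_\Om\Theta_s\leq2\pi n\ell\,\big(1-\beta(1,s)\big)+C|s|n|\la|^2 .
$$
Since $\beta(1,1)=2$, the choice $s=1$ gives $\ell\leq C|\la|^2$. The choices $s=\pm80$ then give
$$\int_\Om(\Theta_{80}+\Theta_{-80})\leq Cn|\la|^2.$$

For $\xi\neq0$, the function $x\mapsto|x-\xi|+|x+\xi|$ is $1$-Lipschitz on the disk $|x|\leq|\xi|/4$. Indeed, its gradient is a sum of two unit vectors, which are within $1/2$ of $-\xi/|\xi|$ and $\xi/|\xi|$ respectively. Taking $\xi=80\,\omega_0$, we conclude that $\Theta_{80}+\Theta_{-80}\geq|H|$ almost everywhere on $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{near}]
Assume that $|\la|$ is small. We will find a trajectory of $Q$ with both ends in $B$ along which $F$ is almost a translation. This is impossible, because $F$ has the same multiplier at the two ends.

\smallskip
{\it Step 1: choice of a trajectory.}
Consider the trajectories on which $Q\,dz^2>0$. Near $b\in B$ there is a coordinate $w$ with $Q\,dz^2=dw^2/w^2$. So the trajectories there are radial, with total transverse measure $2\pi$. Call a trajectory singular if it ends at a zero, at a simple pole, or at $\infty$, which we regard as a marked point. By Lemma \ref{mass}, at most $12n$ trajectories issue from these points.

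By the structure theorem for trajectories \cite{J,St}, the nonsingular trajectories with an end in $B$ have both ends in $B$ and fill finitely many disjoint strips, bounded by singular trajectories. Each strip is the image of a horizontal Euclidean strip under a univalent map $\Phi$ with $\Phi^*Q=1$. There are at most $12n$ strips, and their widths add up to $\pi n$. Keep only the strips of width at least $1/10$, and in each of them keep the middle third. The remaining trajectories have transverse measure at least $n/2$.

Discard those that meet $\partial\Om$ at a point where $|Q|\leq20|\omega_0|$. By Lemma \ref{region}(2), their transverse measure is at most
$$
\sqrt{20}\int_{\partial\Om}|\omega_0|^{1/2}|dz|\leq Cn|\la| .
$$
Discard also the trajectories $T$ for which
\begin{equation}\label{bad}
\int_{T\cap X}\Big|\frac{F^*Q}{Q}-1\Big|\,|Q|^{1/2}|dz|>\frac{|\la|}{10}.
\end{equation}
By Lemma \ref{almost} and Fubini's theorem, their transverse measure is also at most $Cn|\la|$. If $|\la|$ is small enough, some trajectory survives. We write it as $\Phi(\R)$, where $\Phi$ is univalent on $|\operatorname{Im}\zeta|<1/30$ and $\Phi^*Q=1$.

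\smallskip
{\it Step 2: the displacement along the trajectory.}
Let $I$ be the open set of $x\in\R$ such that $\Phi(x)\in\Om$ and
$$
F(\Phi(x))=\Phi(x+u(x))\quad\text{for some } u(x)\in\C \text{ with } |u(x)|<2|\la| .
$$
The function $u$ is well defined and smooth on $I$. In the coordinates $w$ at the two ends, $\Phi(\zeta)$ is a constant multiple of $e^{\zeta}$ and of $e^{-\zeta}$ respectively, while $F(w)=\rho w+O(w^2)$. So $I$ contains neighborhoods of $\pm\infty$, and
\begin{equation}\label{ends}
u(-\infty)=\la,\qquad u(+\infty)=-\la .
\end{equation}

Let $x\in I$. By the Koebe theorem, $\Phi'(\zeta)/\Phi'(x)=1+O(|\la|)$ for $|\zeta-x|\leq2|\la|$. So at the point $\Phi(x)$ we have $|v|\leq3|\la|\,|\Phi'(x)|=3|\la|\,|Q|^{-1/2}$. Since $|\omega_0|\geq0.9\,|\la|^2/|v|^2$ on $\overline\Om$, this gives
\begin{equation}\label{small}
|Q|\leq10|\omega_0|\quad\text{at } \Phi(x).
\end{equation}
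Differentiating the equation for $u$, we get $1+u'=F'(\Phi(x))\,\Phi'(x)/\Phi'(x+u)$. Hence $|u'|\leq1/10$, and $F^*Q/Q=(1+u')^2$ at $\Phi(x)$. It follows that
$$
\Phi(x)\in X\qquad\text{and}\qquad|u'(x)|\leq|F^*Q/Q-1|\,(\Phi(x)).
$$

Let $(-\infty,x_0)$ be the maximal half-line contained in $I$. Since (\ref{bad}) fails for our trajectory, $|u-\la|\leq|\la|/10$ on this half-line. Suppose that $x_0<\infty$. By continuity, $\Phi(x_0)$ lies in $\overline\Om$ and satisfies (\ref{small}). By the choice of the trajectory, it does not lie on $\partial\Om$. Also $F(\Phi(x_0))=\Phi(x_0+u_0)$ for some $u_0$ with $|u_0|\leq1.1|\la|$. So $x_0\in I$, against maximality. Therefore $x_0=+\infty$, and we have a contradiction with (\ref{ends}).
\end{proof}

\section{The parameter plane}\label{sec4}

We now apply Theorem \ref{gap} at the critical points of the multiplier and at the centers of hyperbolic components. From here on, constants other than $\delta$ may depend on $d$.

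\subsection{Components, limbs and copies}\label{facts}

We use the following classical facts. See \cite{DH1,DH2,M} for $d=2$, \cite{EMS,Sch} for all $d$, and \cite{H} for (F3).

\smallskip
(F1) For a hyperbolic component $W$ of period $n$, the Riemann map $\psi_W$ can be normalized so that the attracting cycle at $\psi_W(\mu)$ has multiplier $\mu^{d-1}$. It extends to a homeomorphism $\overline\D\to\overline W$. Distinct components of the same period have disjoint closures. The center $\psi_W(0)$ is a simple zero of $c\mapsto f_c^n(0)$.

\smallskip
(F2) Let $\mu_0^{d-1}=e^{2\pi ip/q}$, with $p/q$ in lowest terms and $q\geq2$. Two parameter rays land at $c_0=\psi_W(\mu_0)$ and bound a wake disjoint from $W$. The part $L$ of $\MM$ in the closed wake is connected. It is called a {\it limb} of $W$ with {\it denominator} $q$. The attracting cycle of $W$ continues analytically through $c_0$ to the whole wake. On $L\sm\{c_0\}$ it is repelling, with combinatorial rotation number $p/q$.

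\smallskip
(F3) (Pommerenke--Levin--Yoccoz inequality.) Let $c\in\MM$, and let $\rho$ be the multiplier of a repelling cycle of period $n$ and combinatorial rotation number $p/q$. Then $|\log\rho-2\pi ip/q|\leq2n\log d/q$ for some value of the logarithm.

\smallskip
(F4) Let $c$ be infinitely renormalizable, with nest $(\MM^m)$. Straightening gives homeomorphisms $\sigma_k:\MM^k\to\MM$. For $m>k$, the set $\sigma_k(\MM^m)$ is a little copy of period $n_m/n_k$, and $\sigma_k(\MM^{m+1})$ lies in a limb with denominator $q_m$ of the main component of that copy. The combinatorial class of $c$ is $\bigcap\MM^m$. If it is a point, then $\MM$ is locally connected at $c$.

\subsection{Multipliers and the shape of components}

Fix $n$. Outside a finite set of parameters, the fixed points of $f_c^n$ are simple. There the pairs $(c,B)$, with $B$ a cycle of period $n$, form a finite unbranched covering of the parameter plane. Filling in the punctures, we obtain a Riemann surface $\PP_n$ with a proper holomorphic projection $\pi:\PP_n\to\C$. The multiplier is a holomorphic function $\rho:\PP_n\to\C$. It is proper, since all periodic points tend to $\infty$ with $c$. Where $\rho\neq1$, the cycle keeps its period and $c$ is a local coordinate. In particular, $\pi$ maps $\{|\rho|<1\}$ bijectively onto the union of the hyperbolic components of period $n$.

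\begin{thm}\label{critical}
Let $\delta$ be the constant of Theorem \ref{gap}. For all $d\geq2$ and $n\geq1$:
\begin{enumerate}
\item the map $\rho:\PP_n\to\C$ has no critical values in $\{0<|\rho|<1+\delta\}$;
\item if $0$ has period $n$ under $f_c$, then all other cycles of period $n$ have $|\rho|\geq1+\delta$.
\end{enumerate}
\end{thm}

\begin{proof}
We first derive Levin's identity \cite{L1} in degree $d$. Let $f=f_c$ and $e_a(z)=1/(z-a)$. Summing the residues of $dy/\big(f'(y)(f(y)-z)(y-a)\big)$, we find that
\begin{equation}\label{push}
f_*e_0=0,\qquad f_*e_a=\frac{e_{f(a)}-e_c}{f'(a)}\quad(a\neq0).
\end{equation}
Differentiation in $a$ gives
$$
f_*(e_a^2)=e_{f(a)}^2-\frac{f''(a)}{f'(a)^2}\,(e_{f(a)}-e_c).
$$
Let $B=\{b_k\}$, with $b_{k+1}=f(b_k)$ and indices mod $n$, be a cycle with $\rho\neq0,1$. Since $\rho\neq1$, the cyclic linear system
$$
A_k-f'(b_k)A_{k+1}=f''(b_k)/f'(b_k)
$$
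has a solution. For $Q_B=\sum_k(e_{b_k}^2+A_ke_{b_k})$, the formulas above yield $Q_B-f_*Q_B=(\sum A_k)\,e_c$. Denoting $d/dc$ by a dot, we have $\dot b_{k+1}=f'(b_k)\dot b_k+1$. Hence
$$
\frac{\dot\rho}{\rho}=\sum_k\frac{f''(b_k)}{f'(b_k)}\,\dot b_k=\sum_k\big(A_k\dot b_k-A_{k+1}(\dot b_{k+1}-1)\big)=\sum_kA_k ,
$$
and so
\begin{equation}\label{levin}
Q_B-f_*Q_B=(\dot\rho/\rho)\,e_c .
\end{equation}

At a critical point of $\rho$ with $\rho\neq0,1$, the function $Q_B$ is therefore adapted to $B$, and Theorem \ref{gap} applies. A critical point with $\rho=1$ would be the common endpoint of two distinct arcs on which $\rho\in(0,1)$. These would project to distinct internal rays of components of period $n$ with a common landing point, contrary to (F1). This proves (1).

Now let $0$ have period $n$. Put $c_j=f^j(0)$ and $Q_0=\sum_{j=1}^{n}e_{c_j}/(f^{j-1})'(c)$. By (\ref{push}), $Q_0-f_*Q_0=S e_c$, where
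$$
S=\sum_{j=0}^{n-1}\frac1{(f^j)'(c)}=\frac{\dot c_n}{(f^{n-1})'(c)} .
$$
By (F1), $S\neq0$. Any other cycle $B$ of period $n$ is repelling, and the $c_j$ are critical points of $f^n$. So by (\ref{levin}), the function $Q_B-(\dot\rho/\rho)S^{-1}Q_0$ is adapted to $B$. Theorem \ref{gap} gives (2).
\end{proof}

\begin{proof}[Proof of the Shape Theorem]
Let $U\subset\PP_n$ be the component of $\{|\rho|<1+\delta\}$ which contains the attracting cycles of $W$. By Theorem \ref{critical}(1), $U\sm\rho^{-1}(0)$ is a connected finite covering of a punctured disk. So $U$ is a disk, with a coordinate $\mu$ in which $\rho$ is a power of $\mu$. By (F1), the exponent is $d-1$, and we can choose $\mu$ so that $\pi=\psi_W(\mu)$ for $|\mu|<1$. Thus $\pi|U$ extends $\psi_W$ to $\D_{R_0}$, where $R_0^{d-1}=1+\delta$.

The other cycles of period $n$ move holomorphically over $W$ and remain repelling. For each of them $\log|\rho|$ is a positive harmonic function on $W$. By Theorem \ref{critical}(2) and the Harnack inequality, it is at least $\frac13\log(1+\delta)$ on $\psi_W(\D_{1/2})$. Hence $\psi_W(\mu)\notin\psi_W(\D_{1/2})$ for $1\leq|\mu|<R_0^{1/3}$. By univalence, the same holds for $1/2<|\mu|<1$.

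Let $\Psi=(\psi_W-\psi_W(0))/\psi_W'(0)$. By the Koebe theorem, $\Psi(\D_{1/2})\supset\D_{1/8}$ and $|\Psi(3/4)|\leq12$. So $\log|8\Psi|$ is a nonnegative harmonic function on the annulus $1/2<|\mu|<R_0^{1/3}$, bounded at the point $3/4$. By the Harnack inequality, $|\Psi|\leq C$ on the circle of radius $R=R_0^{1/6}$, and hence inside it. This proves (1).

By the Koebe theorem, $W$ contains a disk of radius $|\psi_W'(0)|/4$, while $\diam W\leq2C|\psi_W'(0)|$ by (1). These disks are disjoint and lie in the bounded set $\MM$. This proves (2).

Let $L$ be the limb attached at $\psi_W(\mu_0)$. By (F2), the cycle of $W$ defines a continuous lift $L\to\PP_n$, which takes the attaching point to the point of $U$ with coordinate $\mu_0$. If $n/q$ is small enough, then (F3) gives $|\rho-\mu_0^{d-1}|\leq Cn/q<\delta$ on the lifted limb. Being connected, the lifted limb lies in $U$, and in the component of $\{|\mu^{d-1}-\mu_0^{d-1}|\leq Cn/q\}$ containing $\mu_0$. Thus $L\subset\psi_W(D(\mu_0,C'n/q))$. By (1) and the Cauchy estimate, $|\psi_W'|\leq C''\diam W$ on this disk, and (3) follows.
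\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of the Rigidity Theorem]
In view of \cite{AKLS}, we may assume that $f_c$ is infinitely renormalizable and that, for some $a>0$, we have $q_m\geq an_m$ for infinitely many $m$. Let $C$ be the constant of the Shape Theorem. As in \cite{L2}, we gain a large factor by straightening: fix $k$ with $an_k\geq C$.

For $m>k$, let $W_m$ be the main component of $\sigma_k(\MM^m)$. It has period $n_m/n_k$. By (F4), $\sigma_k(\MM^{m+1})$ lies in a limb $L_m$ of $W_m$ with denominator $q_m$. For infinitely many $m$ we have $q_m\geq Cn_m/n_k$, and then part (3) of the Shape Theorem gives
$$
\diam\sigma_k(\MM^{m+1})\leq\diam L_m\leq\diam W_m .
$$
The components $W_m$ are distinct, so their diameters tend to $0$ by part (2). Hence $\sigma_k(\bigcap\MM^m)$ is a point. Since $\sigma_k$ is injective, $\bigcap\MM^m=\{c\}$, and (F4) completes the proof.
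\end{proof}

\subsection{Final remarks}

\smallskip $\bullet$
The period enters the bound for limbs only through the Yoccoz inequality (F3). A version of that inequality for the dividing fixed points of renormalizations, with a constant independent of the period, would replace (\ref{cond}) by $\limsup q_m=\infty$. We do not prove such a version.

\smallskip $\bullet$
Conjecture 1.2 of \cite{D} asserts more than the Shape Theorem. In particular, it says that each little copy has diameter comparable to that of its main component, which would imply MLC. By part (2) of the Shape Theorem, it would be enough to know that little copies are uniformly small when their main components are small.

\begin{thebibliography}{AKLS}

\bibitem[AKLS]{AKLS} A. Avila, J. Kahn, M. Lyubich and W. Shen. Combinatorial rigidity for unicritical polynomials. Ann. of Math. 170 (2009), 783--797.

\bibitem[BG]{BG} A. Belova and I. Gorbovickis. Critical points of the multiplier map for the quadratic family. arXiv:1902.10444.

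\bibitem[BS]{BS} I. Benjamini and O. Schramm. Recurrence of distributional limits of finite planar graphs. Electron. J. Probab. 6 (2001).

\bibitem[Ch]{Ch} D. Cheraghi. Combinatorial rigidity for some infinitely renormalizable unicritical polynomials. Conform. Geom. Dyn. 14 (2010).

\bibitem[CS]{CS} D. Cheraghi and M. Shishikura. Satellite renormalization of quadratic polynomials. arXiv:1509.07843.

\bibitem[DH1]{DH1} A. Douady and J. H. Hubbard. \'Etude dynamique des polyn\^omes complexes. Publ. Math. d'Orsay, 1984--85.

\bibitem[DH2]{DH2} A. Douady and J. H. Hubbard. On the dynamics of polynomial-like mappings. Ann. Sci. \'Ec. Norm. Sup. 18 (1985), 287--343.

\bibitem[D]{D} D. Dudko. On the MLC Conjecture and the Renormalization Theory in Complex Dynamics. arXiv:2512.24171.

\bibitem[DL1]{DL1} D. Dudko and M. Lyubich. Local connectivity of the Mandelbrot set at some satellite parameters of bounded type. arXiv:1808.10425.

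\bibitem[DL2]{DL2} D. Dudko and M. Lyubich. MLC at Feigenbaum points. arXiv:2309.02107.

\bibitem[EMS]{EMS} D. Eberlein, S. Mukherjee and D. Schleicher. Rational parameter rays of the Multibrot sets. arXiv:1410.6729.

\bibitem[E]{E} A. Epstein. Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality. Stony Brook IMS preprint, 1999.

\bibitem[H]{H} J. H. Hubbard. Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz. In: Topological Methods in Modern Mathematics, Publish or Perish, 1993.

\bibitem[J]{J} J. A. Jenkins. Univalent Functions and Conformal Mapping. Springer, 1958.

\bibitem[K]{K} J. Kahn. A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics. Stony Brook IMS preprint, 2006.

\bibitem[KKL]{KKL} J. Kahn, A. Kapiamba and M. Lyubich. MLC for parabolically bounded primitive renormalization. arXiv:2606.27272.

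\bibitem[KL1]{KL1} J. Kahn and M. Lyubich. A priori bounds for some infinitely renormalizable quadratics: II. Decorations. Ann. Sci. \'Ec. Norm. Sup. 41 (2008).

\bibitem[KL2]{KL2} J. Kahn and M. Lyubich. A priori bounds for some infinitely renormalizable quadratics: III. Molecules. In: Complex Dynamics: Families and Friends, A K Peters, 2009.

\bibitem[L1]{L1} G. Levin. Multipliers of periodic orbits of quadratic polynomials and the parameter plane. Israel J. Math. 170 (2009), 285--315.

\bibitem[L2]{L2} G. Levin. Rigidity and non local connectivity of Julia sets of some quadratic polynomials. Comm. Math. Phys. 304 (2011); arXiv:0710.4406.

\bibitem[Ly]{Ly} M. Lyubich. Dynamics of quadratic polynomials, I--II. Acta Math. 178 (1997), 185--297.

\bibitem[M]{M} J. Milnor. Periodic orbits, external rays and the Mandelbrot set: an expository account. Ast\'erisque 261 (2000); arXiv:math/9905169.

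\bibitem[Mir]{Mir} C. Miranda. Sur un nouveau crit\`ere de normalit\'e pour les familles de fonctions holomorphes. Bull. Soc. Math. France 63 (1935), 185--196.

\bibitem[Sch]{Sch} D. Schleicher. On fibers and local connectivity of Mandelbrot and Multibrot sets. arXiv:math/9902155.

\bibitem[St]{St} K. Strebel. Quadratic Differentials. Springer, 1984.

\end{thebibliography}

\end{document}
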